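\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}

\title{Recurrence of outer billiards around arbitrary polygons\\ and strictly convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every orbit of the outer billiard around $K$ is recurrent if $K$ is any convex polygon or any strictly convex body. No arithmetic or smoothness condition is required. Both cases follow from a bound on the area of wandering sets which holds for every convex table. For the mixed situation, in which the boundary has both straight and curved parts, we show that both behaviours occur. Every sufficiently long stadium has an open set of orbits escaping to infinity, while infinitely many shorter ones are recurrent.

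\medskip\noindent{\it Keywords}: outer billiard; Moser--Neumann problem; recurrence; resonance; oscillating terms; wandering set.

\noindent{\it Mathematics Subject Classification}: 37C83, 37A40, 37J40.
\end{abstract}

\section{Introduction and the main results}

Let $K\subset\R^2$ be a compact convex set with nonempty interior, called a \emph{table}. A point $z\notin K$ lies on two support lines of $K$. The outer billiard map $T$ selects one of them, according to a fixed orientation, and reflects $z$ in the point of contact. This map is defined outside countably many rays, preserves area, and is invertible up to null sets. The question of Neumann and Moser \cite{Mos} is whether its orbits can go to infinity.

There are two classical stability theorems. Moser \cite{Mos} and Douady \cite{Dou} proved that all orbits are bounded if
\begin{equation}\label{smooth}
\partial K\ \text{is of class } C^6 \text{ and has positive curvature.}
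\end{equation}
Vivaldi and Shaidenko \cite{VS}, Ko{\l}odziej \cite{Kol}, and Gutkin and Sim\'anyi \cite{GS} reached the same conclusion if
\begin{equation}\label{quasi}
K\ \text{is a quasi-rational polygon,}
\end{equation}
which means that certain areas attached to the sides are all commensurable.

Neither theorem extends to its whole class. In 2007, Schwartz \cite{S1} found unbounded orbits for the Penrose kite, and he then did so for all irrational kites \cite{S2}. In 2026, Sorrentino \cite{Sor} proved that a typical centrally symmetric, strictly convex $C^1$ table has orbits tending to infinity, which answered \cite[Question 6.9]{S3}.

A stronger kind of instability was found in 2009 by Dolgopyat and Fayad \cite{DF}: for the half-disc, a whole open set escapes to infinity. This leaves open the form of Moser's question that concerns typical orbits. \emph{Can a set of positive area escape to infinity when the table is a polygon, or when it is strictly convex?} We know of no earlier answer for either class.

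In this paper we show that the answer is negative for both. Let $h(\theta)$ be the support function of $K$ and $w(\theta)=h(\theta)+h(\theta+\pi)$ its width. The measure $\sigma=h''+h$ is the length of $\partial K$, distributed according to the direction of the normal. Its atoms are the lengths of the segments in $\partial K$. Split it into atomic and non-atomic parts, $\sigma=\sigma^a+\sigma^c$, and put
\[
S=\int_{[0,2\pi)} w\,d\sigma^a,\qquad M=\int_{[0,2\pi)} w\,d\sigma^c .
\]
These two areas measure the straight and the curved part of the boundary. A measurable set $W\subset\R^2\setminus K$ is \emph{wandering} if the sets $T^nW$, $n\ge0$, are pairwise disjoint up to null sets. We write $|W|$ for its area.

\begin{theorem}\label{T1}
There is an absolute constant $C$ such that, for every table $K$ and every wandering set $W$,
\[
|W|\le C\min\{S,M\}.
\]
\end{theorem}

We call a table \emph{recurrent} if $\liminf_{n\to\infty}|T^nz-z|=0$ for almost every $z\notin K$.

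\begin{corollary}\label{C1}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[$(A_1)$] $\partial K$ contains no segment;
\item[$(A_2)$] $K$ is a polygon or, more generally, the segments in $\partial K$ have full length.
\end{itemize}
Then $K$ is recurrent. In particular, the orbits that tend to infinity fill a set of area zero, and there is no nonempty wandering open set.
\end{corollary}

\begin{remark}
Thus \eqref{smooth} and \eqref{quasi} can be dropped altogether, provided that boundedness of all orbits is replaced by recurrence of almost all. By \cite{S1,Sor}, such a weakening is unavoidable. The corollary does not say that almost every orbit is bounded.
\end{remark}

The straight part also controls the speed of every single orbit. Let $\|\cdot\|$ be the norm whose unit ball is $K-K$.

\begin{theorem}\label{T2}
There is an absolute constant $C$ such that, for every table and every infinite forward orbit,
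\[
\limsup_{n\to\infty}\frac{\|T^nz\|^2}{n}\le C\,\frac{S}{|K|}.
\]
In particular, $|T^nz|=o(\sqrt n)$ if $K$ is strictly convex.
\end{theorem}

The bound $O(\sqrt n)$ was obtained for smooth tables, in all even dimensions, in \cite{ACT}.

For the mixed situation $S>0$, $M>0$, we consider the stadium $K_\ell$, the Minkowski sum of the unit disc and a segment of length $\ell>0$. Its boundary is $C^1$. Put
\begin{equation}\label{Lambda}
\Theta=\int_0^\pi\frac{dt}{(2+\ell\sin t)^2},\qquad \Lambda(\ell)=4\ell\,\Theta .
\end{equation}

\begin{theorem}\label{T3}
\textup{(i)} If $\Lambda(\ell)>2$, then $K_\ell$ has a nonempty open set of points $z$ with $|T^nz|\asymp\sqrt n$ as $n\to\infty$.

\textup{(ii)} If $\Lambda(\ell)=4\sin^2\frac{\pi}{2k}$ for an integer $k\ge2$, then $K_\ell$ is recurrent.
\end{theorem}

\begin{example}
On $(0,\pi/2)$ we have $2\cos t+\ell\sin t<2+\ell\sin t<2+\ell t$. Integration gives
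\begin{equation}\label{Lbounds}
4-\frac{16}{4+\pi\ell}<\Lambda(\ell)<4 .
\end{equation}
So (i) applies to every $\ell\ge4/\pi$. Since $\Lambda$ is continuous and $\Lambda(0)=0$, every value in (ii) is attained. The case $k=2$ is $\Lambda=2$, so the strict inequality in (i) is necessary.
\end{example}

\begin{remark}
By (i), Corollary \ref{C1} fails for $C^1$ tables in general, and the rate $\sqrt n$ in Theorem \ref{T2} is attained. By (ii), the converse of Corollary \ref{C1} is false. We do not determine all recurrent tables in the mixed situation, even among stadiums.
\end{remark}

We now describe the proof and the origin of its ingredients.

Boyland \cite{Boy} showed that an outer billiard is a harmonic oscillator with impacts, driven at resonance by the force $\sigma$. Our treatment of it has parallels with the work of Wang, Piao and Wang \cite{WPW} on the resonant Duffing equation $\ddot x+n^2x+g(x)+\psi'(x)=p(t)$ with periodic $\psi$. They exchange the roles of time and angle (see also \cite{Lev}), remove the resonance by a rotation, and show that the remaining oscillating term is harmless because its average is a small oscillatory integral. Here analogous steps lead to an exact system, valid for every convex table, whose oscillating term is a sawtooth function integrated against $\sigma$.

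Since $\sigma$ is only a measure, stationary phase and the twist theorem, which are used in \cite{WPW}, are not available. For the curved part, we replace stationary phase by Wiener's theorem. The straight part does not average out. However, when its phases are aligned, the system carries a closed chain of copies of $K$ and $-K$. This is the necklace of \cite{VS,Kol,GS}, and approximate alignment was used by Culter \cite{Tab} to find periodic orbits. We show that the area crossing an approximate necklace is small. In both cases we obtain almost invariant curves in place of invariant ones. That small flux implies recurrence is an idea of Dolgopyat \cite{Dol}; see also \cite{KO}.

The escape mechanism in Theorem \ref{T3}(i), an accelerating elliptic island of a sawtooth map, is that of \cite{DF}; see also \cite{dSD}. For the stadium, the first correction to the sawtooth map vanishes in suitable coordinates, and this makes the proof short.

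Sections \ref{s2}--\ref{s4} contain the proofs of Theorems \ref{T1} and \ref{T2}. Section \ref{s2} introduces the coordinates, Section \ref{s3} averages the curved part, and Section \ref{s4} constructs the almost invariant curves. Theorem \ref{T3} is proved in Section \ref{s5}. The Appendix states the classical results that we use and proves two technical lemmas.

\section{Action-angle coordinates}\label{s2}

Put $\nu(\theta)=(\cos\theta,\sin\theta)$ and $e(\theta)=\nu'(\theta)$. We regard $\sigma$ as a $2\pi$-periodic measure on $\R$. The point of $\partial K$ with outer normal $\nu(\theta)$ is $P(\theta)=h\nu+h'e$, and $dP=e\,d\sigma$. At an atom, $P(\theta^-)$ and $P(\theta^+)$ are the ends of the corresponding segment. We fix the orientation by
\[
T\big(P(\theta)+re(\theta)\big)=P(\theta)-re(\theta),\qquad r>0 .
\]

Outer billiards commute with orientation-preserving affine maps. Such a map multiplies $S$ and $M$ by its determinant, because $S$ is a sum of areas of parallelograms and $S+M$ is twice the mixed area of $K$ and $K-K$. By John's theorem, we may therefore assume in Sections \ref{s2}--\ref{s4} that $K$ lies between the discs of radii $1$ and $2$ about the origin. Then $2\le w\le4$ and $\sigma([0,2\pi))\le4\pi$. In these sections the constants $C$, $c$, and those implied by $O(\cdot)$ and $\asymp$, are absolute.

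Define
\[
\sigma_j(E)=\sigma(E+j\pi),\qquad \bar\sigma=\sigma_0+\sigma_1,\qquad \tau(t)=\int_0^t\frac{ds}{w(s)^2}.
\]
The measure $\sigma_j$ depends only on the parity of $j$, and $w''+w=\bar\sigma$.

\subsection{A rotation transformation}

Consider an infinite forward orbit $z_n=T^nz$. Write $z_n=P_n+r_ne(\theta_n)$, where $P_n=P(\theta_n)$ and $\theta_n$ is not an atom of $\sigma$. Choose the angles so that $0\le\theta_0<2\pi$ and
\[
\theta_{n+1}=\theta_n+\pi+\phi_n,\qquad 0<\phi_n<\pi .
\]
The rotation transformation
\[
t_n=\theta_n-n\pi
\]
removes the resonant half-turn and leaves $t_{n+1}=t_n+\phi_n$. Put $V_n=(-1)^n(P_n-P_{n+1})$. Comparing the two expressions for $z_{n+1}$, and using $dP=e\,d\sigma$, we get
\begin{equation}\label{V}
V_n=r_ne(t_n)-r_{n+1}e(t_{n+1}),\qquad V_n-V_{n-1}=\int_{t_{n-1}}^{t_{n+1}}e(s)\,d\sigma_{n-1}(s).
\end{equation}
On the $n$-th \emph{step} $t_n\le t<t_{n+1}$, define
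\begin{equation}\label{v}
v(t)=\langle V_n,\nu(t)\rangle=r_n\sin(t-t_n)+r_{n+1}\sin(t_{n+1}-t)>0 .
\end{equation}
Finally, put $A_n=r_nr_{n+1}\sin\phi_n$ and $m_n=\bar\sigma((t_n,t_{n+1}))$.

\begin{lemma}\label{L1}
On the $n$-th step, $0\le w-v\le\phi_nm_n$. Moreover,
\begin{equation}\label{dAn}
A_n-A_{n-1}=r_n\int_{t_{n-1}}^{t_{n+1}}\sin(t_n-s)\,d\sigma_{n-1}(s).
\end{equation}
We always have $|r_{n+1}-r_n|\le4$ and $A_n\le4r_n$. If $r_n\ge C$, then $\phi_n\asymp1/r_n$ and $A_n\asymp r_n\asymp|z_n|$.
\end{lemma}

\begin{proof}
Since $v(t)=\langle P_n,\nu(t+n\pi)\rangle+\langle P_{n+1},\nu(t+(n+1)\pi)\rangle$, we have
\[
w(t)-v(t)=\int_{t_n}^t\sin(t-s)\,d\sigma_n(s)+\int_t^{t_{n+1}}\sin(s-t)\,d\sigma_{n+1}(s),
\]
which gives the first claim. By \eqref{v}, $A_n=r_n\langle V_n,\nu(t_n)\rangle$ and $A_{n-1}=r_n\langle V_{n-1},\nu(t_n)\rangle$. So \eqref{dAn} follows from \eqref{V}, and $A_n=r_nv(t_n)\le4r_n$. Next,
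\[
(r_n-r_{n+1})^2+4r_nr_{n+1}\sin^2(\phi_n/2)=|V_n|^2\le16 .
\]
Hence $|r_{n+1}-r_n|\le4$. For large $r_n$ we also get $\phi_n\le C/r_n$, and so $v\asymp1$. The remaining claims follow from $v(t_n)=r_{n+1}\sin\phi_n$ and $A_n=r_nv(t_n)$.
\end{proof}

\subsection{Exchange of the roles of time and angle}

We now take the direction $t$ as the time, and an interpolation of the index $n$ as the angle. On the $n$-th step, define
\begin{align}
\psi(t)&=n+\frac{r_n\sin(t-t_n)}{v(t)}=n+1-\frac{r_{n+1}\sin(t_{n+1}-t)}{v(t)},\label{psi}\\
A(t)&=A_n-\int_{(t_n,t]}v\,(\psi-n-1)\,d\sigma_n+\int_{(t,t_{n+1})}v\,(\psi-n)\,d\sigma_{n-1}.\label{A}
\end{align}
Let $B$ be the $2$-periodic sawtooth function with $B(x)=x-1$ on $(0,2)$ and $B(0)=0$. It is odd.

\begin{lemma}\label{L2}
The function $\psi$ is continuous and increasing, and $\psi(t_n)=n$. On the $n$-th step, $\psi'=A_n/v^2$ and $|A-A_n|\le4m_n$. In the sense of measures,
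\begin{equation}\label{exact}
dA=-v\,\big[B(\psi)\,d\sigma_0+B(\psi+1)\,d\sigma_1\big].
\end{equation}
In particular, $A$ varies by at most $L:=32\pi$ during any time interval of length $2\pi$.
\end{lemma}

\begin{proof}
The claims about $\psi$ follow from \eqref{v} and \eqref{psi}, and the bound on $A-A_n$ is clear. Inside a step, \eqref{exact} is the differential of \eqref{A}, for either parity of $n$.

By \eqref{psi}, $r_n\sin(t_n-s)=-v(s)(\psi(s)-n)$ for $t_{n-1}<s<t_{n+1}$. Hence \eqref{dAn} says that $A$ is continuous at $t_n$. The right side of \eqref{exact} has no atom there either, since $\sigma_n(\{t_n\})=0$ and the coefficient of $\sigma_{n-1}$ vanishes.
\end{proof}

For an orbit tending to infinity, Lemma \ref{L1} gives $\phi_n\ge c/(r_0+4n)$ for large $n$. Therefore $t_n\to\infty$, and $A(t)\to\infty$ as $t\to\infty$. Far from the table, $v$ can be replaced by $w$.

\begin{lemma}\label{L3}
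Suppose that $R\ge C$, $0<t'-t\le2\pi$, and $R/4\le A\le2R$ on $[t,t']$. Then every step meeting $[t,t']$ has $\phi_n\asymp1/R$. Moreover, $v=w+O(1/R)$ on $[t,t']$, and
\begin{equation}\label{phase}
\psi(t')-\psi(t)=\int_t^{t'}A\,d\tau+O(1/R).
\end{equation}
\end{lemma}

The proof is given in the Appendix.

\subsection{Counting the orbits of a wandering set}

Let $W$ be wandering. For every measurable set $Y$,
\begin{equation}\label{count}
\big|\{z\in W:\ T^nz\in Y\text{ for some }n\ge0\}\big|\le\sum_{n\ge0}|T^nW\cap Y|\le|Y| .
\end{equation}
When $Y$ is a disc, the convergence of the sum shows that almost every $z\in W$ visits $Y$ only finitely often. So \emph{almost every orbit starting in $W$ tends to infinity}.

The next lemma transfers \eqref{count} to the cylinder $(\R/2\Z)\times\R$ with coordinates $(\psi,A)$. We write $E^\varepsilon$ for the $\varepsilon$-neighbourhood of a set $E$ in this cylinder.

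\begin{lemma}\label{L4}
Fix $K$, $s\in\R$, a sign $\pm$, and $0<\varepsilon<1/2$. There is $R_1$ with the following property. Let $W$ be wandering and let $E\subset(\R/2\Z)\times[R_1,\infty)$. Then the points of $W$ whose orbit satisfies $(\psi(t),A(t^\pm))\in E$, for some $t\in s+2\pi\Z$ with $t>t_0$, lie in a set of area at most $2|E^\varepsilon|$.
\end{lemma}

The proof is given in the Appendix.

\section{The oscillating terms}\label{s3}

In \eqref{exact}, the phase $\psi$ runs at a speed of order $A$. We show that, for most values of $A$, the curved part of the boundary contributes almost nothing over one period, whatever the initial phase.

\begin{lemma}\label{L5}
For each $0<\eta<1$ there is a set $G_\eta\subset(0,\infty)$ with $|G_\eta\cap[X/2,X]|\ge X/4$ for all large $X$, and with the following property. If $R\in G_\eta$, $s\in2\pi\Z$, $s\ge t_0$ and $|A(s)-R|\le L$, then
\[
|A(s+2\pi)-A(s)|\le C(S+\eta).
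\]
\end{lemma}

\begin{proof}
Let $R\ge C/\eta$ and $|A(s)-R|\le L$. Then $|A-R|\le2L$ on $[s,s+2\pi]$. By Lemma \ref{L3}, replacing $v$ by $w$ in \eqref{exact} causes an error $O(\eta)$. The atoms of $\sigma_0$ and $\sigma_1$ then contribute at most $2S$.

Cut $[0,2\pi]$ into finitely many intervals $I$ of length at most $\eta$. By \eqref{phase},
\[
|\psi(s+t)-\beta_I-R\tau(t)|\le C_1\eta\qquad(t\in I),
\]
where $C_1$ is absolute and the constant $\beta_I$ depends on the orbit. Choose real trigonometric polynomials $B^\pm(x)=\sum_{|k|\le N}b_k^\pm e^{i\pi kx}$ such that $|b_0^\pm|\le C\eta$ and
\[
B^-(x)\le B(x')\le B^+(x)\quad\text{whenever }|x-x'|\le C_1\eta .
\]
Then, for $j=0,1$,
\[
\Big|\int_Iw(t)\,B(\psi(s+t)+j)\,d\sigma_j^c(t)\Big|\le C\eta\,\sigma_j^c(I)+\sum_{0<|k|\le N}\big(|b_k^+|+|b_k^-|\big)\Big|\int_Iw\,e^{i\pi kR\tau}d\sigma_j^c\Big| .
\]
Let $\Delta_\eta(R)$ be the last sum, added over all $I$ and $j$. It does not depend on the orbit, and we have shown that
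\[
|A(s+2\pi)-A(s)|\le2S+C\eta+\Delta_\eta(R).
\]

Since $\tau$ is a homeomorphism, the image of $w\,\sigma_j^c|_I$ under $\tau$ has no atoms. Wiener's theorem and the Cauchy--Schwarz inequality give $X^{-1}\int_0^X\Delta_\eta(R)\,dR\to0$. So we may take $G_\eta=\{R\ge C/\eta:\ \Delta_\eta(R)\le\eta\}$.
\end{proof}

\section{Existence of almost invariant curves}\label{s4}

By Lemma \ref{L5}, the circles $A=R$ with $R\in G_\eta$ are almost invariant when $S$ is small. When $M$ is small, we need different curves.

\subsection{A chain of copies of the table}

In this subsection a \emph{time} is a real number together with a side, $t=s^\pm$, so that $P(t)$ is always defined. Put $V(t)=P(t)-P(t+\pi)=w\nu+w'e$, and define the invertible affine map
\[
\Xi_t(p)=(\chi,\alpha)=\Big(\frac{\langle P(t)-p,\nu(t)\rangle}{w(t)},\ \det\big(V(t),P(t)-p\big)\Big).
\]
Its Lipschitz constant is at most $C$. It maps $K$ onto a convex set in the strip $0\le\chi\le1$, and it sends $P(t)$ to $(0,0)$ and $P(t+\pi)$ to $(1,0)$.

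\begin{lemma}\label{L6}
For fixed $p$, the function $t\mapsto\Xi_t(p)$ satisfies
\begin{equation}\label{island}
d\chi=\alpha\,d\tau,\qquad d\alpha=-w\,\big[(\chi-1)\,d\sigma_0+\chi\,d\sigma_1\big].
\end{equation}
\end{lemma}

\begin{proof}
Put $X=h-\langle p,\nu\rangle$. Then $\chi=X/w$ and $\alpha=wX'-w'X$, which gives the first equation. Since $X''+X=\sigma_0$ and $w''+w=\sigma_0+\sigma_1$, we have $d\alpha=(w-X)\,d\sigma_0-X\,d\sigma_1$.
\end{proof}

For $0<\chi<1$, the second equation in \eqref{island} is \eqref{exact} with $(\psi,v)$ replaced by $(\chi,w)$. Since $B$ is odd, $-\Xi_t(p)$ solves the same equations in the strip $-1<\chi<0$.

Let $\mathcal C_t$ be the counterclockwise arc of $\partial K$ from $P(t)$ to $P(t+\pi)$. Define
\[
\gamma_t=\Big(\Xi_t(\mathcal C_t)\cup\big(-\Xi_t(\mathcal C_{t+\pi})\big)\Big)+(2\Z,0).
\]
This curve is the lower boundary of the chain formed by the sets $\pm\Xi_t(K)+(2k,0)$, $k\in\Z$. Over each open interval between consecutive integers, it is the graph of a convex function $\Gamma_t$. Over each integer it contains a point or one vertical segment. It projects to a simple closed curve of length at most $C$ on the cylinder $(\R/2\Z)\times\R$, and it lies in $|\alpha|\le C$. Hence
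\begin{equation}\label{tube}
|\gamma_t^{\,\delta}|\le C(\delta+\delta^2)\qquad(\delta>0).
\end{equation}
Let $D_t$ be the open region below $\gamma_t$.

\subsection{The flux through the chain}

Fix $0<\delta<1$. Choose $0\le c_1<\dots<c_J<2\pi$, with $J\ge1$, so that the atoms of $\bar\sigma$ in $[0,2\pi)$ at all other points have total mass at most $\delta$. Extend the sequence by $c_{i+J}=c_i+2\pi$, and put $\mu_i=\bar\sigma((c_i,c_{i+1}))$. Then
\begin{equation}\label{mu}
\mu_1+\dots+\mu_J\le M+\delta .
\end{equation}

Fix $0<\varepsilon<1/2$. By Dirichlet's theorem on simultaneous approximation, there are arbitrarily large $R$ with
\begin{equation}\label{align}
R\,\tau(2\pi)\in2\Z,\qquad \operatorname{dist}\big(R\,\tau(c_i),2\Z\big)\le\varepsilon\quad\text{for all }i .
\end{equation}
Take such an $R\ge C/\varepsilon$. Along an orbit, put
\[
Y(t)=\big(\chi(t),\alpha(t)\big)=\big(\psi(t)-R\tau(t),\ A(t)-R\big).
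\]
We follow $Y$ through the times $\dots,c_i^-,c_i^+,c_{i+1}^-,\dots$. A \emph{crossing} is a pair $(t,t')$ of consecutive times such that $Y(t)\in D_t$ and $Y(t')\notin D_{t'}$.

\begin{lemma}\label{L7}
\textup{(a)} At a crossing $(c_i^-,c_i^+)$, the point $Y(c_i^+)$ lies within $C\varepsilon$ of $\gamma_{c_i^+}\cup(\Z\times[-C,C])$.

\textup{(b)} At a crossing $(c_i^+,c_{i+1}^-)$, the point $Y(c_{i+1}^-)$ lies within $C(\mu_i+\varepsilon)$ of $\gamma_{c_{i+1}^-}$.
\end{lemma}

\begin{proof}
At a crossing, $\alpha(t)\le C$ and $\alpha(t')\ge-C$. By Lemma \ref{L2}, $|\alpha|\le C$ between the two times, so Lemma \ref{L3} applies.

(a) Write $s=c_i$ and
\[
k(x)=-w(s)\big[B(x)\,\sigma_0(\{s\})+B(x+1)\,\sigma_1(\{s\})\big].
\]
By Lemma \ref{L6} and the oddness of $k$, we have $\Gamma_{s^+}=\Gamma_{s^-}+k$ outside $\Z$. On the orbit, $\chi$ does not jump at $s$, and $\alpha$ jumps by $k(\psi(s))+O(1/R)$.

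If $\operatorname{dist}(\chi(s),\Z)\le\varepsilon$, the claim holds. Otherwise, \eqref{align} gives $k(\psi(s))=k(\chi(s))+O(\varepsilon)$. Therefore
\[
0\le\alpha(s^+)-\Gamma_{s^+}(\chi(s))=\alpha(s^-)-\Gamma_{s^-}(\chi(s))+O(\varepsilon)\le C\varepsilon .
\]

(b) Write $t=c_i^+$ and $t'=c_{i+1}^-$, and let
\[
\Phi(\chi,\alpha)=\big(\chi+(\tau(t')-\tau(t))\,\alpha,\ \alpha\big).
\]
By \eqref{exact} and \eqref{phase},
\begin{equation}\label{free}
Y(t')=\Phi\,Y(t)+O(\mu_i+\varepsilon).
\end{equation}
In the same way, Lemma \ref{L6} gives $\Xi_{t'}=\Phi\,\Xi_t+O(\mu_i)$ on $K$. Between $t$ and $t'$, the endpoints of $\mathcal C_t$ and $\mathcal C_{t+\pi}$ move along $\partial K$ by at most $\mu_i$. If we parametrize all these arcs proportionally to length, we obtain parametrizations of $\Phi(\gamma_t)$ and $\gamma_{t'}$ at distance at most $C\mu_i$ from each other.

The linear homotopy between the two curves stays within $C\mu_i$ of $\gamma_{t'}$. So a point farther from $\gamma_{t'}$ lies below one of the curves if and only if it lies below the other. The point $\Phi\,Y(t)$ lies below $\Phi(\gamma_t)$. Hence it belongs to $D_{t'}$ or lies within $C\mu_i$ of $\gamma_{t'}$. Since $Y(t')\notin D_{t'}$, the claim follows from \eqref{free}.
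\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
It suffices to treat a bounded wandering set $W$. For its orbits, $A(t)$ is uniformly bounded on $t_0\le t\le t_0+2\pi$. For almost all of them, $A(t)\to\infty$.

First fix $0<\eta<1/2$ and take a large $R\in G_\eta$. For almost every $z\in W$, there is $s\in2\pi\Z$ with $s>t_0$ and $A(s)\le R<A(s+2\pi)$. Then $|A(s)-R|\le L$, and Lemma \ref{L5} gives
\[
R-C(S+\eta)\le A(s)\le R .
\]
Lemma \ref{L4}, with $\varepsilon=\eta$, yields $|W|\le C(S+\eta)$. Letting $\eta\to0$, we get $|W|\le CS$.

Next fix $\delta$, then $\varepsilon$, and then a large $R$ satisfying \eqref{align}. For almost every $z\in W$, the point $Y(t)$ belongs to $D_t$ at the first of our times and fails to do so at all late ones. So the orbit has a crossing.

By Lemma \ref{L7}, at the end of this crossing $(\psi,A)$ lies in one of the sets described there, translated by $(R\tau(t'),R)$. Since $R\tau(2\pi)\in2\Z$, the translated sets depend only on $i$ modulo $J$. Apply Lemma \ref{L4} to each of these $2J$ sets. By \eqref{tube} and \eqref{mu},
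\[
|W|\le C\sum_{i=1}^J(\mu_i+\varepsilon)\le C(M+\delta)+CJ\varepsilon .
\]
Let $\varepsilon\to0$ and then $\delta\to0$. This gives $|W|\le CM$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{C1}.}
Condition $(A_1)$ means $S=0$, and $(A_2)$ means $M=0$. So every wandering set is null. For a disc $U$ outside $K$, the points of $U$ that never return to $U$ form a wandering set. Hence almost every point of $U$ returns to $U$, and then does so infinitely often. Applying this to a countable base of discs proves recurrence. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}.}
In our normalization, $\|z\|\asymp|z|$ and $|K|\asymp1$. Fix $\eta$ and an orbit, and consider an index $n$ for which $|z_n|$ is very large. Put $a_j=A(2\pi j)$, and choose $j_1$ with $2\pi j_1\le t_n<2\pi(j_1+1)$. Then $X:=a_{j_1}\asymp|z_n|$, and $a_1<X/2$.

The intervals with endpoints $a_j$ and $a_{j+1}$, for $1\le j<j_1$, cover $[X/2,X]$. Each has length at most $L$. By Lemma \ref{L5}, each one that meets $G_\eta\cap[X/2,X]$ has length at most $C(S+\eta)$. So there are at least $cX/(S+\eta)$ intervals of this kind.

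For each of them, the period $[2\pi j,2\pi(j+1)]$ contains at least $cX$ steps, by Lemma \ref{L3}. Hence $n\ge cX^2/(S+\eta)$. Letting $\eta\to0$ completes the proof. \qed

\section{On the mixed situation}\label{s5}

In this section we prove Theorem \ref{T3}. Constants may now depend on $\ell$. Place the stadium so that $w(t)=2+\ell|\sin t|$. Then $\tau(\pi)=\Theta$ and
\[
P(t)=\nu(t)+\tfrac\ell2e(0)\quad(0<t\le\pi),\qquad P(t+\pi)=-P(t).
\]
This formula selects an endpoint of each segment, so $T$ is defined at all distant points. The orbits constructed in Subsection \ref{escape} never use this convention. By central symmetry, $V_n=P(t_n)+P(t_{n+1})$.

\subsection{The return map}

Write $w_n=w(t_n)$, and introduce the corrected action
\[
\cA_n=r_nw_n+\frac{w_n^2}{6r_n}.
\]
Let $n_j$ be the index $n$ for which $t_n\le j\pi<t_{n+1}$, and put
\[
x_j=\tfrac12\,r_{n_j}(j\pi-t_{n_j}),\qquad p_j=\Theta\,\cA_{n_j}.
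\]

\begin{lemma}\label{L8}
If $p_j$ is large, then $0\le x_j<1$ and
\begin{equation}\label{return}
\begin{aligned}
p_{j+1}&=p_j-\Lambda\,(x_j-\tfrac12)+O(p_j^{-2}),\\
n_{j+1}+x_{j+1}&=n_j+x_j+p_{j+1}+O(p_j^{-2}).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we may take $j=0$. We write $r=r_n$ and $\phi=\phi_n$.

\smallskip
\emph{Step 1. Steps with $0<t_n<t_{n+1}\le\pi$.}
Here $V_n=\nu(t_n)+\nu(t_{n+1})+\ell e(0)$. Put $g=\tan(\phi/2)$. Evaluating \eqref{v} at the two ends of the step gives
\[
(r_{n+1}+g)\sin\phi=w_n,\qquad(r_n+g)\sin\phi=w_{n+1}.
\]
Consequently $\phi=w_n/r+O(r^{-2})$, and
\begin{equation}\label{stad}
(r_{n+1}+g)\,w_{n+1}=(r_n+g)\,w_n=\frac{w_nw_{n+1}}{\sin\phi}.
\end{equation}
Thus $r_nw_n$ changes in one step by
\[
-g\,(w_{n+1}-w_n)=-\frac{w_n^2(w_{n+1}-w_n)}{2r_nw_n}+O(r^{-3}).
\]
The term $w_n^2/(6r_n)=w_n^3/(6r_nw_n)$ changes by the opposite amount, up to $O(r^{-3})$. Hence
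\begin{equation}\label{reg1}
\cA_{n+1}=\cA_n+O(r^{-3}).
\end{equation}

Let $\tilde w$ solve $\tilde w''+\tilde w=0$ and agree with $w$ at $t_n$ and $t_{n+1}$. Then $\int_{t_n}^{t_{n+1}}\tilde w^{-2}\,dt=\sin\phi/(w_nw_{n+1})$. Since $w''+w=2$ on the step,
\[
w=\tilde w-(t-t_n)(t_{n+1}-t)+O(\phi^4).
\]
Therefore
\[
\tau(t_{n+1})-\tau(t_n)=\frac{\sin\phi}{w_nw_{n+1}}\Big(1+\frac{\phi^2}{3w_n}+O(r^{-3})\Big).
\]
By \eqref{stad}, the reciprocal of this number is
\[
rw_n+\frac{w_n^2}{2r}-\frac{w_n^2}{3r}+O(r^{-2})=\cA_n+O(r^{-2}).
\]
That is,
\begin{equation}\label{reg2}
\cA_n\big(\tau(t_{n+1})-\tau(t_n)\big)=1+O(r^{-3}).
\end{equation}

\emph{Step 2. The step with $t_n\le0<t_{n+1}$.}
Now $V_n=\nu(t_n)+\nu(t_{n+1})$, so \eqref{v} gives $r_{n+1}=r_n=\cot(\phi/2)$. Hence $\phi<2/r$ and $\phi=2/r+O(r^{-3})$. It follows that $0\le x_0<1$, and
\[
\tfrac12rt_n=-x_0,\qquad \tfrac12rt_{n+1}=1-x_0+O(r^{-2}).
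\]
For $m=n$ and $m=n+1$ we have
\[
\cA_m=r(2+\ell|t_m|)+\frac2{3r}+O(r^{-2}),\qquad \tau(t_m)=\frac{t_m}4\Big(1-\frac{\ell|t_m|}2+O(r^{-2})\Big).
\]
In the product, the terms linear in $|t_m|$ cancel, so $\cA_m\tau(t_m)=\frac12rt_m+O(r^{-2})$. We conclude that
\begin{equation}\label{cross}
\begin{gathered}
\cA_{n+1}=\cA_n-4\ell\,(x_0-\tfrac12)+O(r^{-2}),\\
\cA_n\tau(t_n)=-x_0+O(r^{-2}),\qquad \cA_{n+1}\tau(t_{n+1})=1-x_0+O(r^{-2}).
\end{gathered}
\end{equation}

\emph{Step 3. Summation.}
By \eqref{reg1} and \eqref{reg2}, there are $O(p_0)$ steps between the indices $n_0+1$ and $n_1$, and $\cA_n=\cA_{n_1}+O(p_0^{-2})$ throughout. Together with \eqref{cross}, this gives the first equation in \eqref{return}.

Split $[0,\pi]$ at $t_{n_0+1}$ and $t_{n_1}$. Use \eqref{reg2} on the middle part and \eqref{cross} at both ends. We obtain
\[
\cA_{n_1}\Theta=(1-x_0)+(n_1-n_0-1)+x_1+O(p_0^{-2}),
\]
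which is the second equation.
\end{proof}

In both parts of the theorem we use the linear map
\[
\mathcal L(y,q)=(y+q-\Lambda y,\ q-\Lambda y).
\]
It has determinant $1$ and trace $2-\Lambda$. By \eqref{Lbounds}, it is a rotation for a suitable Euclidean norm $|\cdot|_*$.

\subsection{Escape for $\Lambda>2$}\label{escape}

Put $x_*=\frac12-\frac1\Lambda\in(0,\frac12)$, so that $-\Lambda(x_*-\frac12)=1$. Choose $\delta>0$ so that $|(y,q)|_*\le2\delta$ implies $|y|\le x_*/2$. For a large integer $N$, put
\[
Z_j=(x_j-x_*,\ p_j-N-j).
\]
The points $z_0$ with $n_0=0$ and $|Z_0|_*<\delta$ contain a nonempty open set, because $t_0$ and $r_0$ can be chosen freely.

Suppose that $|Z_j|_*\le\frac32\delta$. Then \eqref{return} gives
\[
Z_{j+1}=\mathcal LZ_j+O\big((N+j)^{-2}\big),
\]
where a priori the first coordinate is only determined modulo $1$. For large $N$, the right side has norm at most $2\delta$. Since $0\le x_{j+1}<1$, the equality then holds without reduction modulo $1$. The errors have sum $O(1/N)$, so induction gives $|Z_j|_*\le\frac32\delta$ for all $j$.

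In particular, $x_j$ never vanishes, so the orbit avoids the lines carrying the segments. Moreover $p_j=N+j+O(1)$, and \eqref{return} gives $n_j\sim j^2/2$. For $n_j\le n\le n_{j+1}$ we have $|z_n|\asymp p_j$. Hence $|z_n|\asymp\sqrt n$, which proves (i).

\subsection{Recurrence for $\Lambda=4\sin^2(\pi/2k)$}

Now $\mathcal L$ is a rotation by the angle $\pi/k$, and $\mathcal L^k=-\mathrm{Id}$. The set
\[
\Pi=\bigcap_{j\in\Z}\mathcal L^j\{y\le\tfrac12\}
\]
is an $\mathcal L$-invariant $2k$-gon, regular for the norm $|\cdot|_*$. Its side on the line $y=\frac12$ is cut out by the half-planes with $j=\pm1$, so it is given by $0\le q\le\Lambda/2$. Its side on $y=-\frac12$ is given by $-\Lambda/2\le q\le0$.

Write $\mathcal L=\Phi\circ\kappa$, where
\[
\kappa(y,q)=(y,q-\Lambda y),\qquad \Phi(y,q)=(y+q,q).
\]
The points $(\pm\frac12,0)$ are vertices of both $\Pi$ and $\kappa\Pi$, and $\Phi$ fixes them. Let $\gamma$ be the curve formed by the translates by $(\Z,0)$ of the arc of $\partial\Pi$ that joins these two points through $q<0$. Define $\gamma'$ from $\kappa\Pi$ in the same way. Since $\Phi(\kappa\Pi)=\Pi$ and $\Phi$ preserves $q$, we have $\Phi(\gamma')=\gamma$.

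For $|y|<\frac12$, the map $\kappa$ sends points below $\gamma$ to points below $\gamma'$. Therefore $\mathcal L$ sends each point below $\gamma$ with $|y|\le\frac12$ into the closure of the region below $\gamma$.

Let $W$ be a bounded wandering set and $N$ a large integer. Put $Z_j=(x_j-\frac12,\ p_j-N)$. Almost every orbit from $W$ tends to infinity. So it has an index $j$ such that $Z_j$ is below $\gamma$ and $Z_{j+1}$ is not. Then $p_j=N+O(1)$, and \eqref{return} gives
\[
Z_{j+1}=\mathcal LZ_j+O(N^{-2})\pmod{(\Z,0)} .
\]
Hence $Z_{j+1}$ lies within $O(N^{-2})$ of $\gamma$.

Near each of the two singular rays, the area element is $r\,dr\,dt=2\,dr\,dx$, and $p=\Theta(2r+2\ell x)+O(1/r)$. So $z_{n_{j+1}}$ lies in a planar set of area $O(1/N)$ that does not depend on the orbit. By \eqref{count}, $|W|=O(1/N)$, and thus $|W|=0$. As in the proof of Corollary \ref{C1}, $K_\ell$ is recurrent. This proves (ii). \qed

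\section{Appendix}

\subsection{Classical results}

Besides standard properties of $h$ and $\sigma$ (see \cite{Sch}), we have used the following three facts.

\emph{John's theorem} \cite{Sch}. Every planar convex body contains an ellipse whose dilate by the factor $2$, about its centre, contains the body.

\emph{Wiener's theorem} \cite{Kat}. If $\mu$ is a finite positive measure on $\R$ without atoms, then
\[
\lim_{X\to\infty}\frac1X\int_0^X\Big|\int e^{iRx}\,d\mu(x)\Big|^2dR=0 .
\]

\emph{Dirichlet's theorem.} Given real numbers $\xi_1,\dots,\xi_J$ and $\varepsilon>0$, there are arbitrarily large integers $k$ with $\operatorname{dist}(k\xi_i,\Z)\le\varepsilon$ for all $i$.

\subsection{Proof of Lemma \ref{L3}}

On a step meeting $[t,t']$, Lemma \ref{L2} gives $A_n\asymp R$. Since $r_n\ge A_n/4$, Lemma \ref{L1} gives $\phi_n\asymp1/R$ and
\[
0\le w-v\le\phi_nm_n=O(1/R).
\]
On such a step we therefore have
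\[
\Big|\psi'-\frac A{w^2}\Big|\le A_n\Big|\frac1{v^2}-\frac1{w^2}\Big|+\frac{|A_n-A|}{w^2}\le Cm_n .
\]
The integral of the left side over $[t,t']$ is at most $C\sum m_n\phi_n\le C/R$. \qed

\subsection{Proof of Lemma \ref{L4}}

After discarding a null set of orbits, we may assume that no $t_n$ belongs to $s+\pi\Z$. Let $t\in s+2\pi\Z$ and $t_n<t<t_{n+1}$. Below, $o(1)$ refers to the limit $A(t^\pm)\to\infty$ and is uniform in the orbit. In this limit $\phi_n\to0$, so the open intervals $(t_n,t)$ and $(t,t_{n+1})$ have $\bar\sigma$-measure $o(1)$. Put
\[
\hat P=P\big((s+n\pi)^-\big),\qquad \hat V=(-1)^n\Big(\hat P-P\big((s+(n+1)\pi)^+\big)\Big),\qquad \zeta=(-1)^n(z_n-\hat P).
\]
The vectors $\hat P$ and $\hat V$ depend only on the parity of $n$, and $\langle\hat V,\nu(s)\rangle=w(s)$.

We have $\zeta=r_ne(t_n)+o(1)$. Also
\[
V_n-\hat V=-\int_{(t_n,t)}e\,d\sigma_n+\int_{(t,t_{n+1})}e\,d\sigma_{n+1},
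\]
so $\langle V_n-\hat V,\nu(t_n)\rangle=o(\phi_n)=o(1/r_n)$. Using $A_n=r_n\langle V_n,\nu(t_n)\rangle$ and \eqref{psi}, we obtain
\[
A_n=\det(\hat V,\zeta)+o(1),\qquad x:=\psi(t)-n=\frac{\langle\zeta,\nu(s)\rangle}{w(s)}+o(1).
\]
The linear map $\zeta\mapsto\big(\langle\zeta,\nu(s)\rangle/w(s),\ \det(\hat V,\zeta)\big)$ preserves area. Indeed, it sends $\hat V$ to $(1,0)$ and $e(s)$ to $(0,w(s))$, while $\det(\hat V,e(s))=w(s)$. Finally, \eqref{A} gives
\[
A(t^+)=A_n-w(s)\,(x-1)\,\sigma_n(\{s\})+o(1),\qquad A(t^-)=A_n+w(s)\,x\,\sigma_{n-1}(\{s\})+o(1).
\]

Thus $(x,A(t^\pm))=F_i(z_n)+o(1)$, where $i\in\{0,1\}$ is the parity of $n$ and $F_0,F_1$ are fixed area-preserving affine maps. Choose $R_1$ so that the error is less than $\varepsilon$. If $(\psi(t),A(t^\pm))\in E$, then $F_i(z_n)$ lies in
\[
\{(x,A):\ -\varepsilon<x<1+\varepsilon,\ (x+i,A)\in E^\varepsilon\}.
\]
This set has area at most $|E^\varepsilon|$. Applying \eqref{count} for both parities proves the lemma. \qed

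\begin{thebibliography}{99}

\bibitem{ACT} P. Albers, A. Chavez Caliz and S. Tabachnikov, Outer symplectic billiard map at infinity, arXiv:2508.15142.

\bibitem{Boy} P. Boyland, Dual billiards, twist maps and impact oscillators, \emph{Nonlinearity} 9 (1996), 1411--1438.

\bibitem{dSD} J. de Simoi and D. Dolgopyat, Dynamics of some piecewise smooth Fermi--Ulam models, \emph{Chaos} 22 (2012), 026124.

\bibitem{Dol} D. Dolgopyat, Bouncing balls in non-linear potentials, \emph{Discrete Contin. Dyn. Syst.} 22 (2008), 165--182.

\bibitem{DF} D. Dolgopyat and B. Fayad, Unbounded orbits for semicircular outer billiard, \emph{Ann. Henri Poincar\'e} 10 (2009), 357--375.

\bibitem{Dou} R. Douady, \emph{Applications du th\'eor\`eme des tores invariants}, thesis, Universit\'e Paris VII, 1982.

\bibitem{GS} E. Gutkin and N. Sim\'anyi, Dual polygonal billiards and necklace dynamics, \emph{Comm. Math. Phys.} 143 (1992), 431--449.

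\bibitem{Kat} Y. Katznelson, \emph{An Introduction to Harmonic Analysis}, 3rd ed., Cambridge University Press, 2004.

\bibitem{Kol} R. Ko{\l}odziej, The antibilliard outside a polygon, \emph{Bull. Polish Acad. Sci. Math.} 37 (1989), 163--168.

\bibitem{KO} M. Kunze and R. Ortega, Escaping orbits are rare in the quasi-periodic Fermi--Ulam ping-pong, \emph{Ergodic Theory Dynam. Systems} 40 (2020), 975--991.

\bibitem{Lev} M. Levi, Quasiperiodic motions in superquadratic time-periodic potentials, \emph{Comm. Math. Phys.} 143 (1991), 43--83.

\bibitem{Mos} J. Moser, Is the solar system stable?, \emph{Math. Intelligencer} 1 (1978), 65--71.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{S1} R. E. Schwartz, Unbounded orbits for outer billiards I, \emph{J. Mod. Dyn.} 1 (2007), 371--424.

\bibitem{S2} R. E. Schwartz, \emph{Outer Billiards on Kites}, Ann. of Math. Studies 171, Princeton University Press, 2009.

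\bibitem{S3} R. E. Schwartz, Survey lecture on billiards, \emph{Proc. Int. Cong. Math. 2022}, Vol. 4, 2392--2429.

\bibitem{Sor} A. Sorrentino, Unbounded orbits in $C^1$-generic centrally symmetric strictly convex outer billiards, arXiv:2610.06418.

\bibitem{Tab} S. Tabachnikov, A proof of Culter's theorem on the existence of periodic orbits in polygonal outer billiards, \emph{Geom. Dedicata} 129 (2007), 83--87.

\bibitem{VS} F. Vivaldi and A. Shaidenko, Global stability of a class of discontinuous dual billiards, \emph{Comm. Math. Phys.} 110 (1987), 625--640.

\bibitem{WPW} Z. Wang, D. Piao and Y. Wang, Boundedness of semilinear Duffing equations at resonance with oscillating nonlinearities, arXiv preprint, December 2013.

\end{thebibliography}
\end{document}
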